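\documentclass[10pt]{article}
\usepackage{amsfonts,a4wide,amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem*{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem*{introdefi}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
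\newcommand{\e}{\varepsilon}

\title{A two-sided Mumford inequality for the modular curves $X_0(p)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that distinct non-CM points of $X_0(p)$ are asymptotically orthogonal in the jacobian as
the prime $p$ grows, up to an error $O(\log p)$ which is independent of their fields of definition.
The proof combines N\'eron symbols, the monodromy of products of elliptic curves and an auxiliary
section on a cover independent of $p$. Isogeny estimates then remove the error term for points of
small degree.
\end{abstract}

\section*{Introduction}

Let $X$ be a curve of genus $g\geq 2$ over a number field, embedded canonically in its jacobian.
Mumford \cite{Mum} observed in 1965 that the N\'eron--Tate pairing of two distinct algebraic points
satisfies
\[
 \langle P,Q\rangle\leq \frac{|P|^2+|Q|^2}{2g}+O_X(1).
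\]
This expresses the fact that two distinct sections of an arithmetic surface meet nonnegatively.
A bound in the other direction requires showing that they do not meet too much. It is false in
general, since two points exchanged by a hyperelliptic involution are opposite vectors. Vojta
\cite{Voj} obtained such a bound when one height is much larger than the other and both are large
in terms of $X$. This says nothing about the most natural pairs on a modular curve, namely Galois
conjugates and Hecke translates, whose heights are essentially equal.

For modular curves, Gross and Zagier \cite{GZ} computed the pairing on Heegner points. Parent
\cite{Par} compared the N\'eron--Tate height with the height of the $j$-invariant on $X_0(p)$, and
used Mumford's inequality there, with error terms which are powers of $p$. On the geometric side,
Hwang and To \cite{HT} bounded the intersection of a curve of $X\times X$ with the diagonal when
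$X$ has large injectivity radius, and Bakker and Tsimerman \cite{BT} developed this for curves of
full level. The injectivity radius of $X_0(p)$ does not grow with $p$, and geometric statements
of this kind give no control on the error terms in heights.

\begin{introdefi}
For $P\in X_0(p)(\Qb)$, let $[P]$ be the class of $(P)-(\infty)$ in $J_0(p)(\Qb)\otimes\R$. We write
$\langle P,Q\rangle$ for the absolute N\'eron--Tate pairing of $[P]$ and $[Q]$, normalised as in
\cite{GZ}, that is, attached to twice the theta divisor. If $P$ is not a cusp, $h(P)$ is the absolute
logarithmic height of $j(P)$.
\end{introdefi}

Our main result determines this pairing to first order on all non-CM points.

\begin{mainthm}
For every $\e>0$ there are constants $p_0(\e)$ and $C(\e)$ with the following property. For every
prime $p\geq p_0(\e)$ and all distinct points $P,Q\in Y_0(p)(\Qb)$ without complex multiplication,
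\begin{align*}
 |\langle P,Q\rangle| &\leq \e\,(h(P)+h(Q))+C(\e)\log p,\\
 |\langle P,P\rangle-\tfrac16 h(P)| &\leq \e\, h(P)+C(\e)\log p .
\end{align*}
\end{mainthm}

The substance of the theorem is the lower bound for $\langle P,Q\rangle$, together with the size of
the error term. Indeed, $\log p$ is negligible against $h(P)$ for every non-CM point of degree
$o(\sqrt p/\log p)$. Any fixed number of conjugates of such a point are therefore almost
orthogonal, and in particular linearly independent. We also find that its height equidistributes
among the newforms of level $p$. Finally, we obtain a bound for the traces of correspondences on
$X_0(p)$. These consequences are stated in section \ref{end}.

We should say plainly where the result stops. It gives no bound on $p$, and so it does not settle
Serre's uniformity problem or determine the rational points of any curve. We have not computed
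$p_0(\e)$ and $C(\e)$. The theorem bounds the angle between $[P]$ and $[Q]$ only when $h(P)$ and
$h(Q)$ are comparable and large against $\log p$.

The proof goes as follows.

$(\mathbf{0})$ In section \ref{setup} we define a height $I(P,Q)$ measuring the congruences between
$P$ and $Q$. A point $(E,C)$ gives an isomorphism $E[N]\cong (E/C)[N]$ for every $N$ prime to $p$,
and congruences on $X_0(p)$ respect these isomorphisms. Hence $I(P,Q)$ is bounded by a height on
$X(N)^4$, a variety \emph{which does not depend on $p$}. In other words, all the curves $X_0(p)$
lie on the diagonal quotient surfaces of Kani and Schanz \cite{KS}.

$(\mathbf{I})$ In section \ref{neron} we estimate the N\'eron symbols in the manner of \cite{GZ},
and reduce the theorem to an upper bound for $I(P,Q)$.

$(\mathbf{II})$ In section \ref{cover} we prove this bound by induction on subvarieties of
$Y(1)^4$. Above each of them, monodromy shows that the relevant divisor is a small fraction of a
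divisor coming from the base, so that a section of small degree vanishes on it to high order.
Gaining positivity on a cover is a familiar idea, see \cite{CZ} and \cite{DD}. The point here is
that finitely many covers serve for all $p$.

$(\mathbf{III})$ In section \ref{end} we conclude, and apply the isogeny estimates of Gaudron and
R\'emond.

\tableofcontents

\section*{Notations}
Throughout, we denote by

\begin{tabular}{ll}
$p$ & a prime number, $p\geq 5$,\\
$X$, $w$ & the curve $X_0(p)$ and its Atkin--Lehner involution,\\
$j_1,j_2$ & the functions $(E,C)\mapsto j(E)$ and $(E,C)\mapsto j(E/C)$ on $X$,\\
$\Hcal$, $d$ & the upper half plane and its hyperbolic distance,\\
$G_N$ & the group $\GL_2(\Z/N\Z)/\{\pm1\}$.
\end{tabular}

\medskip\noindent
Implied constants are absolute unless a subscript indicates otherwise. Sums over $v$ run over the
places of a sufficiently large number field $K$. The absolute value $|\cdot|_v$ extends a standard
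one of $\Q$, and $n_v=[K_v:\Q_v]/[K:\Q]$. For $P\in Y_0(p)(\Qb)$ we put
\[
 H_v(P)=\log^+|j_1(P)|_v+\log^+|j_2(P)|_v,\qquad H(P)=\sum_v n_vH_v(P).
\]
By \cite[Theorem 1.1]{Paz}, the heights of two $j$-invariants related by an isogeny of degree $m$
differ by at most $10+12\log m$. In particular
\begin{equation}\label{pazuki}
 H(P)=2h(j_k(P))+O(\log p)\qquad (k=1,2).
\end{equation}

\section{Setup of the problem and local distances}\label{setup}

\subsection{The intersection height}

Let $\Xcal$ be the coarse moduli scheme of $X_0(p)$ over $\Z$. We use the following facts from
\cite{DR}.

$\bullet$ The functions $j_1,j_2$ define finite morphisms $\Xcal\to\P^1_\Z$. Over $\Z[1/p]$ the
scheme $\Xcal$ is smooth, with geometrically irreducible fibers.

$\bullet$ The geometric fiber at $p$ consists of two lines crossing at the supersingular points,
where the local equation is $xy=p^k$ with $k\leq3$. In particular $\Xcal$ remains normal over every
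ring of integers.

$\bullet$ The two cusps are disjoint sections of the smooth locus. The formal neighbourhoods of
$\infty$ and $0$ have a parameter $q$, corresponding respectively to the pairs
$(\mathbb{G}_m/q^{\Z},\mu_p)$ and $(\mathbb{G}_m/q^{p\Z},\langle q\rangle)$.

There are at most four elliptic points on $X$. They satisfy $j_1=j_2\in\{0,1728\}$ and have
ordinary reduction at $p$.

\begin{defi}
Let $P\neq Q$ be points of $X(\Qb)$. If $v$ is finite, the corresponding sections of $\Xcal$ agree
exactly modulo some ideal $(z)$ of the valuation ring, and we put $i_v(P,Q)=-\log|z|_v$. If $v$ is
archimedean and $P,Q$ are not cusps, we put $i_v(P,Q)=\log^+(1/r)$, where $r$ is the least
hyperbolic distance between lifts of $P$ and $Q$ to $\Hcal$. For $P,Q$ in $Y_0(p)$ we set
\[
 I(P,Q)=\sum_v n_v\, i_v(P,Q).
\]
\end{defi}

The description of the cusps gives, at every finite place,
\begin{equation}\label{cusps}
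 i_v(P,\infty)+p\,i_v(P,0)=\log^+|j_1(P)|_v,\qquad
 i_v(P,\infty)+i_v(P,0)=\frac{H_v(P)}{p+1}.
\end{equation}

\begin{defi}
A pair $(P,Q)$ of distinct points of $Y_0(p)(\Qb)$ is \emph{admissible} if $P$ is non-CM and $Q$ is
either non-CM or an elliptic point. We attach to it the point
\[
 \mathbf{j}(P,Q)=(j_1(P),j_2(P),j_1(Q),j_2(Q))\in\A^4(\Qb).
\]
\end{defi}

\begin{lem}\label{trivial}
Every admissible pair satisfies $I(P,Q)\leq H(P)+H(Q)+O(1)$.
\end{lem}

\begin{proof}
Between two non-CM curves there is at most one cyclic isogeny up to sign. Hence
$j_k(P)\neq j_k(Q)$ for some $k$. At a finite place, $i_v(P,Q)$ is at most $-\log$ of the chordal
distance between these two values, because $j_k$ is a morphism on $\Xcal$. At an archimedean place
the same holds up to $O(1)$, because $j:\Hcal\to\P^1(\C)$ is Lipschitz for the hyperbolic and
chordal metrics. The product formula gives the lemma.
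\end{proof}

\subsection{Auxiliary level structures}

For $N\geq3$, let $Y(N)$ parametrise the pairs $(E,\phi)$ with
$\phi:E[N]\cong(\Z/N\Z)^2$, and let $X(N)$ be its compactification. We keep all the geometric
components. The group $G_N$ acts by $\alpha\cdot(E,\phi)=(E,\alpha\phi)$, with quotient $X(1)$. As
integral model we take the normalisation of the $j$-line over $\Z[\zeta_N]$. Its cusps are
disjoint sections, each with formal parameter $t=q^{1/N}$ \cite[10.9]{KM}.

Let $\lambda_v(x,x')$ and $c_v(x)$ be $G_N$-invariant Weil functions for the diagonal of $X(N)^2$
and for the reduced divisor of cusps, given by this model at the finite places. We refer to
\cite{Sil} for Weil functions of closed subschemes.

\begin{defi}
For $x,x'\in Y(N)$, we put $\delta_v(x,x')=\max(0,\lambda_v(x,x')-c_v(x))$. For
$g=(\alpha,\beta)\in G_N^2$ and $\mathbf{x}=(x_1,x_2,x_3,x_4)\in Y(N)^4$, we put
\[
 \delta_{g,v}(\mathbf{x})=\min\big(\delta_v(\alpha x_1,x_3),\,\delta_v(\beta x_2,x_4)\big),\qquad
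 \delta_g(\mathbf{x})=\sum_v n_v\,\delta_{g,v}(\mathbf{x}).
\]
\end{defi}

At a finite place, $\delta_v=\lambda_v$ unless $x$ and $x'$ reduce to the same cusp. In that case,
if $t$ and $t'$ are their parameters,
\begin{equation}\label{logdist}
 \delta_v(x,x')=\log^+\big(1/|1-t'/t|_v\big).
\end{equation}
The same formulas define $\delta_\nu$ and $\delta_{g,\nu}$ for a discrete valuation $\nu$ of a
function field over $\Qb$. The reason for subtracting $c_v$ is that the covers between the curves
$X(N)$ then behave as if they were unramified.

\begin{lem}\label{splitting}
Let $n\geq5$ be prime. Let $\mathbf{x}$ be a point of $Y(3n)^4$ over a function field over $\Qb$,
with image $\bar{\mathbf{x}}$ in $Y(3)^4$, and let $\nu$ be a discrete valuation of this field.
For $\bar g\in G_3^2$, at most one lift $g\in G_{3n}^2$ of $\bar g$ has
$\delta_{g,\nu}(\mathbf{x})>0$, and
\[
 \sum_{g\mapsto\bar g}\delta_{g,\nu}(\mathbf{x})=\delta_{\bar g,\nu}(\bar{\mathbf{x}}).
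\]
\end{lem}

\begin{proof}
It is enough to prove the analogous statement for one pair of coordinates. The cover
$X(3n)\to X(3)$ is Galois with group $\GL_2(\F_n)$. Away from the cusps it is \'etale, and the
statement is clear. At a cusp it is given by $t\mapsto t^n$. The statement then follows from
\eqref{logdist} and the factorisation $1-u^n=\prod_{\zeta^n=1}(1-\zeta u)$, in which at most one
factor has positive valuation.
\end{proof}

Assume now that $p\nmid N$. A level $N$ structure on $E$ induces one on $E/C$. Choosing such
structures for the two points of an admissible pair, we obtain a point $\mathbf{x}\in Y(N)^4$ above
$\mathbf{j}(P,Q)$, which we call a \emph{lift} of $(P,Q)$. Another choice for $P$ replaces
$(x_1,x_2)$ by $(\alpha x_1,\alpha x_2)$. Only the \emph{diagonal} elements of $G_N^2$ appear in
the next statement, and this is the source of the gain in section \ref{cover}.

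\begin{prop}\label{comparison}
For every lift $\mathbf{x}$ of an admissible pair $(P,Q)$,
\[
 I(P,Q)\leq\sum_{\alpha\in G_N}\delta_{(\alpha,\alpha)}(\mathbf{x})+\frac{H(P)}{p}
 +O_N\big(\log(2+H(P))\big).
\]
\end{prop}

\begin{proof}
We bound $i_v(P,Q)$ at each place where it is positive.

Suppose that $v$ is finite and that $P$ does not reduce to a cusp. Then the four $j$-invariants are
$v$-integral. Let $f$ be a regular function on the model of $Y(N)^2$ over the ring of integers of
$\overline{K_v}$, and consider
\[
 \Pi_P(T)=\prod_{\alpha\in G_N}\big(T-f(\alpha x_1,\alpha x_2)\big).
\]
Its coefficients are the values at $P$ of functions on $Y_0(p)$ which are integral over the ring of
the affine $j_1$-line. By normality, these functions are regular on $\Xcal$ minus the cusps. Hence
$\Pi_P$ and $\Pi_Q$ agree to precision $i_v(P,Q)$. Since $f(x_3,x_4)$ is a root of $\Pi_Q$,
\[
 i_v(P,Q)\leq-\sum_\alpha\log|f(\alpha x_1,\alpha x_2)-f(x_3,x_4)|_v .
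\]
Take for $f$ a general integral linear combination of generators of the coordinate ring. As the
residue field is infinite, the right-hand side is then
$\sum_\alpha\delta_{(\alpha,\alpha),v}(\mathbf{x})$.

Suppose that $v$ is finite and that $P,Q$ reduce to the same cusp, with parameters $q,q'$. Put
$\rho=-\log|1-q'/q|_v$. By \eqref{cusps}, $i_v(P,Q)=\rho+H_v(P)/(p+1)$. If
$\rho>-2\log|N|_v$, Hensel's lemma gives $N$-th roots $t,t'$ of $q,q'$ with
$-\log|1-t'/t|_v\geq\rho+\log|N|_v$. These roots define level structures on $P$ and $Q$. For these
structures, the two points of $Y(N)$ coming from $P$ have parameters $t$ and $t^p$. Those coming
from $Q$ lie at the same cusps and have parameters $t'$ and $t'^p$. Therefore in all cases
\[
 \rho\leq\max_\alpha\delta_{(\alpha,\alpha),v}(\mathbf{x})-2\log|N|_v .
\]

Finally suppose that $v$ is archimedean, and let $r<1$ be the distance from $P$ to $Q$. Transport
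the level structure along a shortest path. For some $\alpha$, the points $\alpha x_1$ and
$\alpha x_2$ are then within hyperbolic distance $r$ of $x_3$ and $x_4$ respectively. On a compact
part of $Y(N)$, this gives $\delta_v\geq\log(1/r)-O_N(1)$. Near a cusp, at imaginary part
$y\ll1+H_v(P)$, we have $|1-t'/t|\ll yr$ if $yr\leq1$. Thus in all cases
\[
 i_v(P,Q)\leq\delta_{(\alpha,\alpha),v}(\mathbf{x})+\log(2+H_v(P))+O_N(1).
\]
We sum over $v$ and use the concavity of the logarithm.
\end{proof}

\section{N\'eron symbols on $X_0(p)$}\label{neron}

Let $P\neq Q$ be non-CM points, and put $a=(P)-(\infty)$ and $b=(Q)-(0)$. The divisor
$(0)-(\infty)$ is torsion, so that
\[
 \langle P,Q\rangle=\sum_v n_v\langle a,b\rangle_v ,
\]
where N\'eron's local symbols are normalised by
$\langle\operatorname{div}f,b\rangle_v=\log|f(b)|_v$. For these symbols, including the case of
divisors with a common point, we refer to \cite{Gro}.

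\subsection{Finite places}

We enlarge $K$ so that the minimal resolution of $\Xcal$ at each finite place $v$ is split
semistable. Let $i'_v$ be the analogue of $i_v$ on this resolution. We have $0\leq i'_v\leq i_v$,
and $i'_v=i_v$ if one of the two points reduces to the smooth locus of $\Xcal$.

\begin{lem}\label{finite}
For finite $v$ we have $\langle a,b\rangle_v=-i'_v(P,Q)+i_v(P,0)+i_v(Q,\infty)+\theta_v$, where
$\theta_v=0$ if $v\nmid p$ and $|\theta_v|\leq3\log p$ if $v\mid p$.
\end{lem}

\begin{proof}
The first three terms are the horizontal intersections, and there is no vertical correction at a
place of good reduction. At $v\mid p$ the correction is, up to sign, the difference of potential
between $Q$ and $0$ when a unit current flows from $P$ to $\infty$ in the reduction graph
\cite{Zha}. It is therefore at most the distance from $P$ to $\infty$. This graph consists of two
vertices joined by edges of length at most $3\log p$.
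\end{proof}

\subsection{Archimedean places}

Fix an archimedean place $v$, and write $\Gamma=\Gamma_0(p)/\{\pm1\}$. For $P\in Y_0(p)(\C)$, let
$y(P)$ be the maximum of $1$ and of the imaginary parts of all lifts of $P$ and $wP$. The
$q$-expansion of $j(p\tau)$ shows that
\begin{equation}\label{cuspheight}
 y(P)\ll1+H_v(P)/p .
\end{equation}
Let $\Dcal$ be the Laplace operator from functions to measures, normalised so that
$\Dcal\log|z|$ is the Dirac mass at $0$. We write $\mathbf{1}_P$ for the Dirac mass at $P$. There
is a function $\kappa(r)=\log^+(1/r)+O(1)$, nonnegative and zero for $r\geq1$, such that
$\Dcal\kappa(d(\cdot,\tau))+\mathbf{1}_\tau$ is the normalised area measure on the ball of radius
$1$ about $\tau$. If $\tau$ lifts a nonelliptic point $P$, we define
\[
 U_P(z)=\sum_{\gamma\in\Gamma}\kappa(d(z,\gamma\tau)),\qquad
 \sigma_P=\Dcal U_P+\mathbf{1}_P .
\]
Thus $\sigma_P$ is a probability measure, and the integral of $U_P$ for the area measure is $O(1)$.

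\begin{lem}\label{orbit}
The density of $\sigma_P$ is $O(y(P))$. Moreover, with $e$ running over the elliptic points,
\[
 U_P(Q)\leq3\,i_v(P,Q)+O(y(P)),\qquad
 \sum_{\gamma\neq1}\kappa(d(\tau,\gamma\tau))\leq2\sum_e i_v(P,e)+O(y(P)).
\]
\end{lem}

\begin{proof}
Consider the points of $\Gamma\tau$ in a ball of radius $1$. Suppose first that $\tau$ is high in
the cusp of $\SL_2(\Z)$. These points then form part of one orbit of the stabiliser of a cusp of
$\Gamma$. In the coordinate where this stabiliser acts by integer translations, their imaginary
part is at most $y(P)$. So there are $O(y(P))$ of them, and for $m\geq2$ the $m$-th nearest to the
centre is at distance $\gg m/y(P)$. All but the nearest contribute $O(y(P))$ to the sums.

Otherwise $\tau$ lies above a fixed compact subset of $Y(1)(\C)$, and there are $O(1)$ such
points. Their mutual distances are $\gg1$, except within groups of two or three around a lift of an
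elliptic point $e$. Within such a group they are comparable to the distance from $P$ to $e$. The
three assertions follow.
\end{proof}

\begin{lem}\label{arch}
We have $\langle a,b\rangle_v=-U_P(Q)+O(y(P)+y(Q))$.
\end{lem}

\begin{proof}
Let $\sigma_\infty$ be Lebesgue measure on $\{1\leq\im\tau\leq2\}/\Z$. There is a function
$U_\infty$, supported on the horoball $\{\im\tau\geq1\}/\Z$ and equal there to
$2\pi\im\tau+O(1)$, with $\Dcal U_\infty=\sigma_\infty-\mathbf{1}_\infty$. Let $\sigma_0$ and $U_0$
be their images under $w$.

By definition $\langle a,b\rangle_v=u(Q)-u(0)$, where
$\Dcal u=\mathbf{1}_P-\mathbf{1}_\infty$. The function $\psi=u+U_P-U_\infty$ satisfies
$\Dcal\psi=\sigma_P-\sigma_\infty$. It is continuous on $X(\C)$ and has finite Dirichlet integral,
and we normalise $u$ so that $\psi$ has mean zero. Then
\[
 \langle a,b\rangle_v=-U_P(Q)+\psi(Q)-\psi(0)+O(y(Q)).
\]
For $R\in\{Q,0\}$, Green's formula and Lemma \ref{orbit} give
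\[
 \int\psi\,\sigma_R-\psi(R)=\int U_R\,(\sigma_P-\sigma_\infty)=O(y(P)).
\]
By Selberg's theorem \cite{Sel}, $\|\nabla\psi\|_2^2\geq\frac3{16}\|\psi\|_2^2$. Hence $\|\psi\|_2$
is bounded by a constant times the $L^2$-norm of the density of $\sigma_P-\sigma_\infty$, which is
$O(y(P)^{1/2})$. By the Cauchy--Schwarz inequality,
$\int\psi\,(\sigma_Q-\sigma_0)\ll(y(P)y(Q))^{1/2}$.
\end{proof}

\subsection{The global estimate}

\begin{prop}\label{global}
Let $P\neq Q$ be non-CM points, and put $\mathcal R=\log p+(H(P)+H(Q))/p$.

$(a)$ We have $-3I(P,Q)-O(\mathcal R)\leq\langle P,Q\rangle\leq O(\mathcal R)$.

$(b)$ With $e$ running over the elliptic points,
\[
 |\langle P,P\rangle-\tfrac16h(P)|\ll\sum_eI(P,e)+\frac{H(P)}p+\log(2+H(P))+\log p .
\]
\end{prop}

\begin{proof}
Assertion $(a)$ follows from Lemmas \ref{finite}, \ref{orbit} and \ref{arch}, together with
\eqref{cusps} and \eqref{cuspheight}.

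For $(b)$ we use the rational section
\[
 \vartheta=\Delta(q)\Big(\frac{dq}{q}\Big)^6=\frac{(dj)^6}{j^4(j-1728)^3}
\]
of the sixth power of the cotangent bundle. It has neither a zero nor a pole at $P$. For a local
coordinate $z$ vanishing at $P$, put
\[
 s_v=\lim_{Q\to P}\big(\langle a,b\rangle_v-\log|z(Q)|_v\big)
 -\tfrac16\log\big|\vartheta/(dz)^6\big|_v(P),
\]
the limit being taken in $X(K_v)$. This does not depend on $z$. By \cite[\S5]{Gro} and the product
formula, $\langle P,P\rangle=\sum_vn_vs_v$.

As a section of the sixth power of the dualising sheaf of $\Xcal$, the form $\vartheta$ has
horizontal divisor
\[
 (\infty)+p\,(0)-6(\infty)-6(0)-4\sum(e_3)-3\sum(e_2),
\]
where $e_k$ runs over the elliptic points of order $k$. Its expansions at the two cusps are
$\Delta(q)(dq/q)^6$ and $p^6\Delta(q^p)(dq/q)^6$. So its vertical divisor is six times the component
of $0$ in characteristic $p$. On the supersingular annuli, where $\vartheta$ has no zero or pole,
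$-\log|\vartheta|_v$ interpolates linearly between $0$ and $6\log p$. At a finite place, take for
$z$ an \'etale coordinate on the resolution, so that $i'_v(P,Q)=-\log|z(Q)|_v$ for $Q$ near $P$.
Lemma \ref{finite} and \eqref{cusps} give
\[
 s_v=\tfrac16\log^+|j(P)|_v+O\Big(\sum_e i_v(P,e)+\frac{H_v(P)}p+\big|\log|p|_v\big|\Big).
\]
At an archimedean place, take the coordinate of $\Hcal$ centred at a lift $\tau$ of $P$. Lemma
\ref{arch} gives
\[
 s_v=-\log\big(|\Delta(\tau)|^{1/6}\im\tau\big)-\sum_{\gamma\neq1}\kappa(d(\tau,\gamma\tau))+O(y(P)).
\]
The first term is $\SL_2(\Z)$-invariant. The $q$-expansions on the fundamental domain show that it
equals $\frac16\log^+|j(P)|_v+O(\log(2+H_v(P)))$. We bound the other terms by Lemma \ref{orbit} and
\eqref{cuspheight}, and sum over $v$.
\end{proof}

\section{The covering argument}\label{cover}

This section is devoted to the following statement. We need it only for $W=\A^4$, but the general
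form is required for the induction.

\begin{prop}\label{key}
Let $W\subset\A^4$ be an irreducible closed subvariety over $\Qb$, and let $\e>0$. There are
constants $p_1$ and $C_1$, depending only on $W$ and $\e$, such that
\[
 I(P,Q)\leq\e\,(H(P)+H(Q))+C_1\log p
\]
for every $p\geq p_1$ and every admissible pair with $\mathbf{j}(P,Q)\in W$.
\end{prop}

We argue by induction on $\dim W$. We may thus discard any proper closed subset of $W$ which does
not depend on $p$. The coordinates of $\A^4$ are called $J_1,\dots,J_4$, and $\Phi_m$ is the
modular polynomial of level $m$.

\subsection{Degenerate cases}

We first dispose of four situations.

$\bullet$ One of $J_1,J_2$ and one of $J_3,J_4$ are constant on $W$. This includes the case
$\dim W=0$. Then $H(P)+H(Q)\ll_W\log p$ by \eqref{pazuki}, and Lemma \ref{trivial} concludes.

$\bullet$ Some $\Phi_m(J_1,J_2)$ vanishes on $W$. As $P$ is non-CM, this forces $p=m$.

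$\bullet$ Some $\Phi_m(J_3,J_4)$ vanishes on $W$, and $J_3$ is not constant. For $p\neq m$ the
point $Q$ must be elliptic, so that $\mathbf{j}(P,Q)$ lies in a fixed proper closed subset of $W$.

$\bullet$ We have $J_1=J_3$ and $\Phi_m(J_2,J_4)=0$ on $W$, or the same with the two pairs
exchanged. Up to applying $w$, the points $P$ and $Q$ are then two distinct subgroups of one non-CM
curve. The two quotients are related by a cyclic isogeny of degree $p^2$, which forces $p^2=m$.

From now on, none of these holds. Let us say that two nonconstant coordinates are \emph{linked} if
they satisfy a modular equation on $W$. This is an equivalence relation. No class contains
$\{1,2\}$ or $\{3,4\}$, and at least one of these two pairs consists of nonconstant coordinates.
Hence we are in one of three cases:

$(A)$ some nonconstant coordinate is linked to no other;

$(B)$ the classes are $\{1,3\}$ and $\{2,4\}$, and $\Phi_m(J_1,J_3)=0$ with $m>1$;

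$(C)$ the classes are $\{1,4\}$ and $\{2,3\}$.

\subsection{Divisors on the covers}

The inverse image of $W$ in $Y(3)^4$ has finitely many irreducible components, each mapping onto
$W$. It is enough to treat the pairs which have a lift in a given component $W_3$.

The functions $\delta_{\bar g,v}$, for $\bar g\in G_3^2$, are generically finite on $W_3$, since
$(J_1,J_2)\neq(J_3,J_4)$. They are built from Weil functions of closed subschemes by differences,
maxima and minima. After blowing up, we obtain a smooth projective model $S$ of $W_3$ on which each
of them is a Weil function for an effective divisor $F_{\bar g}$. We fix a very ample divisor $L$
on $S$ such that every $L+F_{\bar g}$ is globally generated. These choices are made \emph{before}
that of the next level.

Let $n\geq5$ be prime, and let $W_{3n}$ be a component of the inverse image of $W_3$ in $Y(3n)^4$.
It is a Galois cover of $W_3$, whose group $M_n$ is its stabiliser in $\GL_2(\F_n)^4$. Choose an
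$M_n$-equivariant smooth projective model $T$ of $W_{3n}$, with a morphism $\pi:T\to S$, on which
each $\delta_{g,v}$ is a Weil function for an effective divisor $E_g$. Lemma \ref{splitting} holds
for all divisorial valuations, including those obtained by blowing up a point of $T$. It therefore
shows that
\begin{equation}\label{decomposition}
 \pi^*F_{\bar g}=\sum_{g\mapsto\bar g}E_g,\qquad\text{with pairwise disjoint supports.}
\end{equation}

Fix a diagonal element $\bar g=(\bar\alpha,\bar\alpha)$. Choosing a representative of $\bar\alpha$
in $\GL_2(\F_3)$, we identify the lifts of $\bar g$ with the pairs
$(\alpha,\beta)\in\GL_2(\F_n)^2$. For $\gamma=(\gamma_1,\dots,\gamma_4)\in M_n$ we have
\begin{equation}\label{action}
 \gamma^*E_{(\alpha,\beta)}=E_{(\gamma_3^{-1}\alpha\gamma_1,\ \gamma_4^{-1}\beta\gamma_2)} .
\end{equation}

\subsection{Monodromy}

Let $\Ecal_1,\dots,\Ecal_4$ be the four elliptic curves over the function field of $W_3$. For
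nonisotrivial families which are pairwise not geometrically isogenous, the joint monodromy is
Zariski dense in the product of the groups $\SL_2$ (\cite[4.4.12]{Del} and Goursat's lemma). By
strong approximation \cite{MVW}, it surjects onto the product of the groups $\SL_2(\F_n)$ for all
large $n$.

If $J_i$ is constant, the level $3$ structure makes $\Ecal_i$ constant. A cyclic isogeny
$\Ecal_i\to\Ecal_k$ between nonisotrivial curves is unique up to sign and nonzero on the rational
$3$-torsion, so it is defined over the function field. For large $n$ it has an invertible matrix
$A$ on the $n$-torsion, which is constant on $W_{3n}$. Every element of $M_n$ then satisfies
$\gamma_k=A\gamma_iA^{-1}$.

To sum up, for large $n$ the group $M_n$ is a product of copies of $\SL_2(\F_n)$, one for each
class of linked coordinates.

\begin{lem}\label{proportion}
Let $n$ be large in terms of $W_3$. In every orbit of the action \eqref{action} on which the
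divisors $E_g$ are nonzero, the proportion of pairs with $\alpha=\beta$ is $O(1/n)$.
\end{lem}

\begin{proof}
In case $(A)$, one copy of $\SL_2(\F_n)$ acts freely on one of $\alpha,\beta$ and trivially on the
other. The proportion is at most $1/(n^3-n)$.

In case $(B)$, let $A$ be the matrix of the cyclic $m$-isogeny $\Ecal_1\to\Ecal_3$. One copy of
$\SL_2(\F_n)$ fixes $\beta$ and conjugates $A^{-1}\alpha$. A nonscalar matrix has at least
$n(n-1)/2$ conjugates under $\SL_2(\F_n)$. So it suffices to show that $A^{-1}\alpha$ is not scalar
when $E_{(\alpha,\beta)}\neq0$ and $n^2>4m$. Let $\nu$ be the valuation of a component of this
divisor, so that $\delta_\nu(\alpha x_1,x_3)>0$.

If $\Ecal_1$ had bad reduction at $\nu$, then by \eqref{logdist} the ratio $q_3/q_1$ of the Tate
parameters would reduce to $1$. But the isogeny gives $q_3=\zeta q_1^r$, with $r$ rational and
$\zeta$ a root of unity. Hence $q_3=q_1$, which contradicts $m>1$. The reduction is therefore good,
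and $\alpha x_1$ and $x_3$ have the same reduction. The isogeny thus reduces to an endomorphism
$\theta$ with cyclic kernel of order $m$, whose matrix on the $n$-torsion is $\pm\alpha^{-1}A$. If
this matrix were scalar, $n^2$ would divide the discriminant of $\theta$, which is at most $4m$ in
absolute value. Then $\theta$ would be an integer, again contradicting $m>1$.

In case $(C)$, let $A$ and $B$ be the matrices of the cyclic isogenies $\Ecal_2\to\Ecal_3$ and
$\Ecal_1\to\Ecal_4$. The action becomes
\[
 (A^{-1}\alpha,\ B^{-1}\beta)\longmapsto
 (\gamma_2^{-1}A^{-1}\alpha\gamma_1,\ \gamma_1^{-1}B^{-1}\beta\gamma_2).
\]
Along an orbit, $s=\det\alpha$ and $t=\tr(A^{-1}\alpha B^{-1}\beta)$ are constant, and $\alpha$ is
equidistributed among the $n^3-n$ matrices of determinant $s$. If $\alpha=\beta$, then $\alpha$ is
a zero of the quadratic form
\[
 Z\longmapsto s\,\tr(A^{-1}ZB^{-1}Z)-t\det Z .
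\]
This form is not zero. Indeed, at the product $Z=u\xi$ of a column and a row, it takes the value
$s\,(\xi A^{-1}u)(\xi B^{-1}u)$. Its zeros therefore lie on $O(n^2)$ lines through the origin, and
each of these contains at most two matrices of determinant $s$.
\end{proof}

\subsection{The auxiliary section}

We keep $\bar g$ diagonal, and write $F=F_{\bar g}$ and $E=\sum_\alpha E_{(\alpha,\alpha)}$, the
sum being over the diagonal lifts of $\bar g$.

\begin{lem}\label{section}
Let $b\geq1$ be an integer. If $n$ is large in terms of $S$, $L$ and $b$, then for every choice of
$W_{3n}$ some positive multiple of $\pi^*L-bE$ has a nonzero section.
\end{lem}

\begin{proof}
Put $k=\dim W$ and $D=\deg\pi$. The numbers $E_g\cdot(\pi^*L)^{k-1}$ are nonnegative and constant
on the orbits of $M_n$. By \eqref{decomposition} their sum is $D\,(F\cdot L^{k-1})$. Lemma
\ref{proportion} therefore gives
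\begin{equation}\label{small}
 E\cdot(\pi^*L)^{k-1}\ll\frac Dn\,(F\cdot L^{k-1}).
\end{equation}
Since the supports in \eqref{decomposition} are disjoint, $\Ocal(E)$ and $\Ocal(\pi^*F)$ have the
same restriction to the scheme $E$. Filtering by the order of vanishing along $E$, we get
\[
 h^0(T,m\pi^*L-bmE)\geq h^0(T,m\pi^*L)-\sum_{r=0}^{bm-1}h^0\big(E,\pi^*(mL-rF)\big).
\]
The difference between $(b+1)mL$ and $mL-rF$ is $r(L+F)+(bm-r)L$, which is globally generated.
Multiplication by a section of it which vanishes at no associated point of $E$ is injective. Hence
each term of the sum is at most $h^0(E,(b+1)m\pi^*L)$. As $\pi^*L$ is nef, the asymptotic
Riemann--Roch theorem gives
\[
 h^0(T,m\pi^*L-bmE)\geq\frac{m^k}{k!}\Big(D\,L^k-kb(b+1)^{k-1}\,E\cdot(\pi^*L)^{k-1}\Big)+o(m^k).
\]
By \eqref{small}, the bracket is positive for large $n$.
\end{proof}

We can now finish the proof of Proposition \ref{key}.

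\begin{proof}
The inverse image of $\Ocal(1,1,1,1)$ on $S$ is big. So there is a constant $c$, depending only on
$S$ and $L$, such that $h_L\leq c\sum_ih(J_i)+O_{S,L}(1)$ outside a proper closed subset of $S$.
Choose $b\geq2c|G_3|/\e$. Then choose $n$ for which Lemma \ref{section} holds for all diagonal
$\bar g$ and all components $W_{3n}$.

The section given by this lemma shows that $h_E\leq h_L/b+O_{W,\e}(1)$ outside a proper closed
subset of $T$. There are finitely many such subsets. We discard their images in $W$, together with
the images of the loci where our birational maps are not isomorphisms. None of this depends on $p$.

Let now $p>n$, and let $\mathbf{x}\in Y(3n)^4$ be a lift of one of the remaining pairs, lying
above $W_3$. Summing over the $|G_3|$ diagonal elements $\bar g$, we obtain
\[
 \sum_{\alpha\in G_{3n}}\delta_{(\alpha,\alpha)}(\mathbf{x})\leq\frac\e2\,(H(P)+H(Q))+O_{W,\e}(1).
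\]
We insert this in Proposition \ref{comparison}, with $N=3n$. For $p\geq4/\e$, the two other terms
there add up to at most $\frac\e2H(P)+O_{W,\e}(1)$.
\end{proof}

\section{End of the proof and use of isogeny estimates}\label{end}

\begin{proof}[Proof of the Theorem]
Apply Proposition \ref{key} to $W=\A^4$, with a small multiple of $\e$ in place of $\e$. This
bounds the terms $I(P,Q)$ and $I(P,e)$ of Proposition \ref{global}, and there are at most four
points $e$, all with $H(e)=O(1)$. For large $p$, the terms $H/p$ and $\log(2+H)$ are at most a
small multiple of $\e H$, up to $O_\e(1)$. Finally, \eqref{pazuki} replaces $H$ by $2h$.
\end{proof}

Expanding the square, we get the height of every divisor supported on a bounded number of points.

\begin{cor}
Let $r\geq1$ and $\e>0$, and let $p$ be large in terms of $r$ and $\e$. For distinct non-CM points
$P_1,\dots,P_r$ and real numbers $m_i\in[-1,1]$, the class $\xi=\sum m_i[P_i]$ satisfies
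\[
 \Big|\langle\xi,\xi\rangle-\frac16\sum_im_i^2\,h(P_i)\Big|\leq\e\sum_ih(P_i)+O_{r,\e}(\log p).
\]
\end{cor}

To remove the error term, we need a lower bound for $h(P)$. It comes from the isogeny estimates of
Gaudron and R\'emond \cite{GR}, which we use in the form of Le Fourn's explicit version of Serre's
theorem \cite{LF}. If a non-CM elliptic curve $E$ over a number field of degree $d$ has a rational
subgroup of order $p$, then
\[
 p\leq10^7d^2\big(\max\{h_{\mathcal F}(E),985\}+4\log d\big)^2 .
\]
Here $h_{\mathcal F}$ is the stable Faltings height, and $h_{\mathcal F}(E)\leq h(j(E))/12+3$. A
non-CM point of $Y_0(p)$ is represented by such a pair over its residue field. Let us call
\emph{small} a sequence of non-CM points $P\in Y_0(p)(\Qb)$ with $p\to\infty$ and
$[\Q(P):\Q]=o(\sqrt p/\log p)$. Along a small sequence, the inequality above gives
\begin{equation}\label{large}
 h(P)/\log p\longrightarrow\infty .
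\end{equation}

\begin{cor}
Fix $r\geq1$. Along a small sequence, choose $r$ distinct points among the Galois conjugates of $P$
and $wP$. Their Gram matrix is $\frac16h(P)\,(\mathrm{Id}+o(1))$. In particular, they are linearly
independent in $J_0(p)(\Qb)\otimes\R$ for large $p$.
\end{cor}

\begin{proof}
By \eqref{pazuki}, all these points have height $h(P)+O(\log p)$. We apply the Theorem and
\eqref{large}.
\end{proof}

The Hecke operators are self-adjoint for the pairing. Hence $[P]$ is the orthogonal sum of
components $[P]_f$, indexed by the newforms $f$ of weight $2$ and level $p$.

\begin{cor}
Fix a prime $\ell$. Along a small sequence, the probability measures
\[
 \frac1{\langle P,P\rangle}\sum_f\big\langle[P]_f,[P]_f\big\rangle\,\mathbf{1}_{a_\ell(f)}
\]
converge weakly to the Plancherel measure
$\dfrac{(\ell+1)\sqrt{4\ell-x^2}}{2\pi((\ell+1)^2-x^2)}\,dx$ on $[-2\sqrt\ell,2\sqrt\ell]$.
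\end{cor}

\begin{proof}
The $k$-th moment is $\langle T_\ell^k[P],[P]\rangle/\langle P,P\rangle$. As $P$ is non-CM, its
$\ell$-isogeny graph is the $(\ell+1)$-regular tree. The divisor $T_\ell^kP$ is the sum of the
endpoints of the walks of length $k$ starting from $P$, and these have height
$h(P)+O_{k,\ell}(1)$. By the Theorem and \eqref{large}, the moment tends to the number of closed
walks, which is the $k$-th moment of the Plancherel measure. All the measures are supported in a
fixed interval, so the convergence of the moments suffices.
\end{proof}

Our last consequence is purely geometric. It is a bound of Hwang--To type which holds in spite of
the short geodesics of $X_0(p)$.

\begin{cor}
Let $\e>0$ and $p\geq p_0(\e)$. Let $Z\subset X\times X$ be an irreducible curve over $\Qb$, other
than the diagonal $\Delta_X$, with degrees $d_1,d_2$ over the two factors. Its trace on
$H^1(X(\C),\Q)$ satisfies
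\[
 |\tr Z|=|d_1+d_2-Z\cdot\Delta_X|\leq\e\,(p+1)(d_1+d_2).
\]
\end{cor}

\begin{proof}
The equality is the Lefschetz formula, and the inequality is trivial if $Z$ is a fiber. The function
$\langle P,Q\rangle$ is a Weil height for the divisor $X\times\infty+\infty\times X-\Delta_X$.
Take points of $Z$ of bounded degree whose height tends to infinity. All but finitely many of them
have distinct non-CM coordinates. We divide the first inequality of the Theorem by a height of
degree one on $Z$, and pass to the limit.
\end{proof}

Let us end with two comments. First, each step of the induction in section \ref{cover} uses one
auxiliary level, and the induction has depth at most four. To make $p_0(\e)$ and $C(\e)$ explicit,
one would have to bound the degrees and heights of the sections of Lemma \ref{section}, which we
have not done. Second, the argument rests on the isomorphisms $E[N]\cong(E/C)[N]$. A nonsplit Cartan
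structure provides no second elliptic curve, and our proof does not apply to the corresponding
modular curves.

\end{document}
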